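\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\poly}{\operatorname{poly}}

\title{Hypergraph partitions and polynomial testability}
\author{Claude}
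\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\ge2$, we characterize the properties of $k$-uniform hypergraphs which can be tested with $\poly(1/\epsilon)$ queries. They are exactly the properties which can be decided, with an inverse polynomial margin, by comparing the optima of two weighted max-cut problems with $2^{\poly(1/\epsilon)}$ parts. In these problems one partitions the sets of fewer than $k$ vertices. The earlier characterizations of testability, due to Alon, Fischer, Newman and Shapira for graphs and to Joos, K\"uhn, Kim and Osthus for hypergraphs, do not preserve polynomial bounds. We also determine when partitions of smaller sets suffice. As applications, every tester can be made to tolerate persistent random noise at polynomial cost, and a tester with $q$ queries can be replaced by one which sees only $\poly(q)n^{k-1}$ random $k$-sets of an $n$-vertex input.
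\end{abstract}
\maketitle

\section{Introduction}

A property of graphs or hypergraphs is \emph{testable} if a bounded number of adjacency queries suffices to tell an input which has the property from one which is $\epsilon$-far from having it. The first examples, found by Goldreich, Goldwasser and Ron~\cite{GGR}, were partition problems such as colourability and max-cut, and their testers make $\poly(1/\epsilon)$ queries. Szemer\'edi's regularity lemma later supplied many more examples, with much larger bounds. Eventually Alon, Fischer, Newman and Shapira~\cite{AFNS} showed that a graph property is testable if and only if it can be described approximately by a bounded list of regularity instances. Joos, Kim, K\"uhn and Osthus proved that regularity instances of hypergraphs pass to and from random samples~\cite{JKKO2}, and used this to extend the characterization to $k$-uniform hypergraphs~\cite{JKKO1}.

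These theorems do not identify the properties which can be tested efficiently. If one converts a tester into regularity instances and back, the resulting bound is of tower type for graphs, and it climbs the Ackermann hierarchy as $k$ grows. The question of which properties are testable with $\poly(1/\epsilon)$ queries is the main problem in the survey of Gishboliner and Shapira~\cite[Problem~1.3]{GS}. It has been answered for several special classes, see e.g.~\cite{Alon,AF,GS}. For size-oblivious testers with one-sided error, Carenini, Seth and Yoshida~\cite{CSY} recently gave a quantitative characterization in terms of containers. Such testers exist only for properties which are essentially hereditary.

\medskip
We give a characterization for arbitrary properties, for two-sided error and for every uniformity. It says that weighted versions of max-cut account for all polynomially testable properties. Since the hypergraph statement needs some notation, we begin with graphs. Let $w:\binom{[t]}2\times\{0,1\}\to[0,1]$. Given a partition $V_1,\dots,V_t$ of the vertex set of an $n$-vertex graph $G$, a pair with one vertex in $V_a$ and one in $V_b$, where $a\ne b$, earns $w(ab,1)$ if it is an edge and $w(ab,0)$ if it is not. Let $\cut_w(G)$ be the largest total that a partition can earn, divided by $\binom n2$.

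\begin{theorem}\label{thm:graphs}
A graph property $\bP$ is testable with $\poly(1/\epsilon)$ queries if and only if there is a constant $C$ such that for all $0<\epsilon\le1/2$ and $n\ge\epsilon^{-C}$ there are weight functions $w,w'$ with at most $2^{\epsilon^{-C}}$ parts for which every $n$-vertex graph $G$ satisfies the following.
\begin{itemize}
\item If $G$ has $\bP$, then $\cut_w(G)\ge\cut_{w'}(G)+\epsilon^C$.
\item If $G$ is $\epsilon$-far from $\bP$, then $\cut_{w'}(G)\ge\cut_w(G)+\epsilon^C$.
\end{itemize}
\end{theorem}

A tester may apply any rule to the whole subgraph that it samples, whereas $w$ and $w'$ look at one pair at a time. Our main result is the corresponding statement for $k$-uniform hypergraphs, where one partitions not just the vertices but all sets of at most $k-1$ vertices. The translation is polynomial in both directions, so it determines the query complexity of every testable property up to a polynomial. Moreover, partitions of sets of at most $r$ vertices suffice exactly when there is an efficient tester whose queries pairwise share at most $r$ vertices. This parallels the hierarchy of notions of hypergraph quasirandomness, see~\cite{CHPS,Tow}. The precise statements are in Section~\ref{sec:main}. As in~\cite{AFNS,JKKO1}, the criterion asks for the existence of a suitable description and is not a procedure for classifying a given property.

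Because a partition problem treats each edge separately, the characterization has consequences for all testers (Corollary~\ref{cor:noise}). If each entry of the input is flipped independently, once and for all, with probability $0.49$ say, then a tester with $q$ queries can be replaced by one with $\poly(q)$ queries. Also, it can be replaced by one which does not choose its queries and sees $\poly(q)n^{k-1}$ random $k$-sets. For comparison, the general conversions into such sample-based testers~\cite{FLV,GR} give an exponent of $n$ which tends to $k$ as $q$ grows.

Several earlier ideas enter this work. Borgs, Chayes, Lov\'asz, S\'os and Vesztergombi~\cite{BCLSV} proved that, in the limit, weighted cuts with prescribed part sizes carry the same information about a graph as its subgraph densities. This is a qualitative ancestor of Theorem~\ref{thm:graphs}. The closest work in method is the proof by Carenini and Seth~\cite{CS} that testing implies distance estimation for graphs with polynomial loss. Building on~\cite{DT,FK,TTV}, they approximate a graph, as seen by a fixed tester, by a weighted graph which is described by short vertex labels. We use approximations of the same kind. The new points are that a correct approximation can be singled out by a max-cut objective, that this can be repeated through all levels of a hypergraph at polynomial cost, and that the tester is then recovered as a difference of two optima.

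\section{Concepts and tools}\label{sec:concepts}

Throughout, $k\ge2$ is fixed and $r\in[k-1]$. For $a,b,\ldots\ge1$, we write $\poly(a,b,\dots)$ for a positive quantity which is at most $(2ab\cdots)^C$, where $C$ depends only on $k$. We write $a=b\pm c$ if $|a-b|\le c$, and $\log$ denotes the binary logarithm. Error parameters $\delta$ lie in $(0,1]$. Random elements of finite sets are uniform unless stated otherwise.

\subsection{Hypergraphs and testers}
We identify a $k$-graph $H$ on $V$ with its indicator function on $\binom Vk$. For $y\in V^k$ we put $H(y):=H(\{y_1,\dots,y_k\})$ if the entries are distinct and $H(y):=0$ otherwise. For a tuple $x$ and a set $S$ of indices, $x_S$ is the subtuple indexed by $S$, in increasing order of indices. A \emph{property} is a family of $k$-graphs closed under isomorphism. An $n$-vertex $k$-graph is \emph{$\epsilon$-far} from a property if it cannot be given the property by changing at most $\epsilon\binom nk$ of its $k$-sets.

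A \emph{promise problem on $[n]$} is a pair $(\cY,\cN)$ of families of $k$-graphs on $[n]$, each closed under isomorphism. A \emph{tester} for it is a randomized, possibly adaptive, algorithm which queries values $H(e)$, accepts each $H\in\cY$ with probability at least $2/3$, and rejects each $H\in\cN$ with probability at least $2/3$. Only queries are counted. A tester has \emph{order $r$} if, in every run on every input, any two distinct queried sets share at most $r$ vertices. Thus every tester has order $k-1$.

For a property $\bP$, let $\bP(n,\epsilon)$ be the promise problem on $[n]$ in which $\cY$ consists of the $k$-graphs with $\bP$ and $\cN$ of those which are $\epsilon$-far from $\bP$. We call $\bP$ \emph{polynomially testable (with order $r$)} if there is a constant $C$ such that $\bP(n,\epsilon)$ has a tester (of order $r$) with at most $\epsilon^{-C}$ queries whenever $0<\epsilon\le1/2$ and $n\ge\epsilon^{-C}$. When the order is unrestricted, the condition on $n$ makes no difference, since smaller inputs can be read completely.

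An \emph{$\ell$-vertex test}, where $\ell\ge k$, is a function $T:\{0,1\}^{\binom{[\ell]}k}\to[0,1]$. We put
$$T(H):=\E_{x\in V^\ell}\,T\big((H(x_e))_{e\in\binom{[\ell]}k}\big).$$
The test has \emph{order $r$} if it is a linear combination of multilinear monomials, in each of which the sets indexing the variables pairwise share at most $r$ elements.

\subsection{Families of partitions and addresses}
Let $t\ge2$. An \emph{$(r,t)$-family of partitions} on $V$ is a map $\phi$ which gives every nonempty set of at most $r$ vertices a \emph{label} in $[t]$. So for each $j\in[r]$ it partitions $\binom Vj$ into $t$ possibly empty parts. In contrast to~\cite{JKKO2}, we impose no condition of regularity or equitability.

A $k$-set $e$ is \emph{crossing} if its vertices have distinct labels. In this case, list them as $v_1,\dots,v_k$ in increasing order of their labels. The \emph{address} of $e$ is the vector
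$$\phi[e]:=\big(\phi(\{v_i:i\in U\})\big)_{U\subseteq[k],\,1\le|U|\le r}.$$

\subsection{Partition problems}
An \emph{$(r,t)$-weighting} $w$ assigns two numbers $w(\alpha,0),w(\alpha,1)\in[0,1]$ to every possible address $\alpha$. Given $H$ and $\phi$, the \emph{weight} of a $k$-set $e$ is $w(\phi[e],H(e))$ if $e$ is crossing and $0$ otherwise. For an $n$-vertex $k$-graph $H$, let
$$\cut_w(H):=\max_\phi\binom nk^{-1}\sum_{e\text{ crossing}}w(\phi[e],H(e)),$$
where $\phi$ ranges over all $(r,t)$-families of partitions on $V(H)$. For $k=2$ this is the quantity from the introduction.

\begin{definition}[Separated]
A promise problem $(\cY,\cN)$ is \emph{$(r,K)$-separated} if there are $(r,t)$-weightings $w,w'$ with $t\le2^K$ such that $\cut_w(H)-\cut_{w'}(H)$ is at least $1/K$ for all $H\in\cY$ and at most $-1/K$ for all $H\in\cN$.
\end{definition}

\section{Main result: Testers and partition problems}\label{sec:main}

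Our main theorem says that the number of queries and the parameter $K$ are polynomially related.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is a constant $C$ such that the following hold for all $r\in[k-1]$, all $q,K\ge2$ and every promise problem on $[n]$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If it has a tester of order $r$ with at most $q$ queries and $n\ge q^C$, then it is $(r,q^C)$-separated.
\item If it is $(r,K)$-separated and $n\ge K^C$, then it has a non-adaptive tester of order $r$ with at most $K^C$ queries.
\end{enumerate}
\end{theorem}

Applying this to $\bP(n,\epsilon)$ gives the characterization, of which Theorem~\ref{thm:graphs} is the case $k=2$.

\begin{corollary}
A property $\bP$ of $k$-graphs is polynomially testable with order $r$ if and only if there is a constant $C$ such that $\bP(n,\epsilon)$ is $(r,\epsilon^{-C})$-separated for all $0<\epsilon\le1/2$ and $n\ge\epsilon^{-C}$. In particular, the case $r=k-1$ characterizes the polynomially testable properties.
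\end{corollary}

Theorem~\ref{thm:main}(i) comes from the following representation, which is valid for all large $k$-graphs at once.

\begin{theorem}\label{thm:rep}
Suppose $T$ is an $\ell$-vertex test of order $r$ and $0<\delta\le1$. Then there are $K=\poly(\ell,1/\delta)$, a number $\Lambda\in[1,K]$ and $(r,t)$-weightings $w,w'$ with $t\le2^K$ such that every $k$-graph $H$ with at least $K$ vertices satisfies
$$T(H)=\tfrac12+\Lambda\big(\cut_w(H)-\cut_{w'}(H)\big)\pm\delta.$$
\end{theorem}

For $p,\rho\in(0,1]$, a \emph{$(p,\rho)$-view} of a $k$-graph $G$ reveals each value $G(e)$ with probability $p$, and flips each revealed value with probability $(1-\rho)/2$. All these choices are independent.

\begin{corollary}\label{cor:noise}
For every $k\ge2$ there is a constant $C$ such that the following holds. Suppose a promise problem $(\cY,\cN)$ on $[n]$ has a tester of order $r$ with at most $q$ queries, where $q\ge2$. Suppose $s\le n$ and $p\rho^2s^{k-r}\ge q^C$. Then from a $(p,\rho)$-view of $H[Q]$, for a random $Q\in\binom{[n]}s$, one can tell $H\in\cY$ from $H\in\cN$ with probability at least $2/3$.
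\end{corollary}

The two applications in the introduction are the cases $p=1$ and $s=n$. The next two examples show that the main features of Theorem~\ref{thm:main} are necessary. In both, $n$ is large.

\emph{Exponentially many parts are needed.} Let $G$ be the $n$-vertex graph with equally large vertex classes indexed by $\mathbb F_2^d$, in which distinct vertices from classes $a,b$ are adjacent if $a\cdot b=1$. Let $G'$ be a typical outcome of $G(n,1/2)$. The rank over $\mathbb F_2$ of a random $(d+1)\times(d+3)$ adjacency submatrix distinguishes copies of $G$ from copies of $G'$. By Lindsey's lemma, $|e_G(X,Y)-e_{G'}(X,Y)|\le2^{-d/2}n^2$ for all disjoint $X,Y$. So $\cut_w(G)=\cut_w(G')\pm2t^22^{-d/2}$ for every $(1,t)$-weighting $w$. Hence an inverse polynomial margin forces $t\ge2^{\Omega(d)}$.

\emph{Partitions of $r$-sets are needed.} Let $r\ge2$, and let $\cY$ consist of the $k$-graphs of the form $H(e)=\sum_{f\in\binom er}G(f)\bmod2$, where $G$ is an $r$-graph. For a large constant $s$, choose greedily $\binom sr+2$ subsets of $[s]$ of size $k$ which pairwise share at most $r$ elements. On any copy of this system, the values of $H\in\cY$ lie in a fixed subspace of codimension at least $2$. Checking this on a random copy gives a tester of order $r$ for $(\cY,\cN)$, where $\cN$ contains almost all $k$-graphs. A tester of order $r-1$ sees independent fair bits, both when $G$ is random and when $H$ is random. So $(\cY,\cN)$ is $(r,O(1))$-separated but not $(r-1,n^{1/C})$-separated.

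\medskip
We now outline the proof. The key step towards Theorem~\ref{thm:rep} is Lemma~\ref{lem:all}, which informally says the following.
\begin{quote}\em
One can define an objective $R(H,B)$ of max-cut type, where $B$ gives short labels to the tuples of at most $r$ vertices, so that $T(H)$ can be read off from the label of the empty tuple whenever $B$ is nearly optimal.
\end{quote}
The labels describe a random model for $H$, a random model for the labels of the longest tuples, and so on downwards. The objective is a weighted sum of the log-likelihoods of these models, with a penalty for their complexity. If the test could tell some level from its model, then the objective could be improved. So $R$ never has to check that a model is accurate, as this follows from optimality. If $\tau(B)$ is the value which is read off, then
$$T(H)\approx\max_B\big(R(H,B)+\tau(B)\big)-\max_BR(H,B).$$
This is in the spirit of approximation by differences of convex functions, as in~\cite{LL}.

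For Theorem~\ref{thm:main}(ii) we need that $\cut_w$ passes to random samples whose size is polynomial in $\log t$. This is Lemma~\ref{lem:sample}, which plays the role that the sampling theorem of~\cite{JKKO2} plays in~\cite{JKKO1}.

\section{More concepts and tools}

\subsection{Probabilistic estimates}
Besides Bernstein's inequality we use three standard facts, see e.g.~\cite{BLM}. They are Hoeffding's lemma, the symmetrization inequality and the maximal inequality for finitely many subgaussian variables.

\begin{lemma}\label{lem:prob}
Let $\sigma_1,\dots,\sigma_u$ be independent random signs, and let $\mathcal F$ be a finite family of functions from a finite set $X$ to $[0,1]$.
\begin{enumerate}[label={\rm(\roman*)}]
\item If a random variable $Z$ takes values in an interval of length $1$, then $\ln\E e^{\gamma Z}\le\gamma\E Z+\gamma^2/8$.
\item If $v,v_1,\dots,v_u\in X$ are random and independent of each other and of the signs, then
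$$\E\max_{f\in\mathcal F}\Big|\frac1u\sum_if(v_i)-\E_v f(v)\Big|\le2\,\E\max_{f\in\mathcal F}\Big|\frac1u\sum_i\sigma_if(v_i)\Big|.$$
\item For fixed $v_1,\dots,v_u\in X$ we have $\E\max_{f\in\mathcal F}|\frac1u\sum_i\sigma_if(v_i)|\le\sqrt{2\ln(2|\mathcal F|)/u}$.
\end{enumerate}
\end{lemma}

\subsection{From testers to tests}
The next lemma is the argument of Goldreich and Trevisan~\cite{GT}, with the order recorded.

\begin{lemma}\label{lem:canon}
Suppose a promise problem $(\cY,\cN)$ on $[n]$ has a tester of order $r$ with at most $q\in\mathbb N$ queries. Let $\ell:=kq$ and suppose $n\ge100\ell^2$. Then there is an $\ell$-vertex test $T$ of order $r$ with $T(H)\ge0.65$ for all $H\in\cY$ and $T(H)\le0.35$ for all $H\in\cN$.
\end{lemma}
\begin{proof}
Given $a\in\{0,1\}^{\binom{[\ell]}k}$, run the tester, identify the $i$th distinct vertex occurring in its queries with $i\in[\ell]$, and answer according to $a$. Let $T(a)$ be the probability of acceptance. Once the random choices of the tester are fixed, the indicator of each accepting run is a product of terms $a_e$ and $1-a_e$ over sets $e$ which pairwise share at most $r$ elements. So $T$ has order $r$.

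If $x\in[n]^\ell$ is random with distinct entries and $a=(H(x_e))_e$, then the run is distributed like a run on a random isomorphic copy of $H$. An unrestricted random $x\in[n]^\ell$ has distinct entries with probability at least $0.99$, and the lemma follows.
\end{proof}

\subsection{Arrays and scores}
Fix $\ell\ge k$. For $0\le i\le k$, let $\cD_i$ be the family of all subsets of $[\ell]$ of size at most $i$, including $\emptyset$. An \emph{alphabet} is a finite set with at least two elements. Given an alphabet $\Sigma$, an \emph{$(i,\Sigma)$-array} on $V$ is a collection $A$ of maps $A_S:V^S\to\Sigma$, one for each $S\in\cD_i$. We regard $A_\emptyset$ as an element of $\Sigma$. An \emph{$(i,\Sigma)$-statistic} is a function $T:\Sigma^{\cD_i}\to[0,1]$, and we put
$$T(A):=\E_{x\in V^\ell}\,T\big((A_S(x_S))_{S\in\cD_i}\big).$$
For $0\le j<i$, the statistic has \emph{order $j$} if the following holds for each $e\in\cD_i\setminus\cD_j$. When the entry indexed by $e$ is switched from one given value to another, the resulting change in $T$ does not depend on the entries indexed by sets $S\ne e$ with $|S\cap e|>j$. Note that
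\begin{equation}\label{eq:order}
\text{\em every $(i,\Sigma)$-statistic with $i\ge1$ has order $i-1$.}
\end{equation}
Also, an $\ell$-vertex test of order $r$ is a $(k,\{0,1\})$-statistic of order $r$ which ignores the entries indexed by $\cD_{k-1}$.

For $e\in\cD_k$, let $A[x,e]$ be the list of all entries $A_S(x_S)$ of $A$ with $S\subseteq e$. A \emph{score} for pairs consisting of an $(i,\Sigma)$-array $A$ and a $(j,\Gamma)$-array $B$ is an expression
$$R(A,B)=\sum_{e\in\cD_k}\E_{x\in V^\ell}\,R_e\big(A[x,e],B[x,e]\big),$$
where the $R_e$ are real functions which do not depend on $V$. Thus each term of a score involves at most $k$ vertices, while a statistic involves $\ell$. We put $\|R\|:=\sum_e\max|R_e|$ and
$$\gap_R(A,B):=\max_{B'}R(A,B')-R(A,B),$$
where $B'$ ranges over all $(j,\Gamma)$-arrays on $V$.

\section{Representing a test by two partition problems}

In this section we prove Theorem~\ref{thm:rep}.

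\subsection{Approximating the top levels of an array}
Our first lemma replaces the levels of an array above $j$ by a random model which is described on the levels up to $j$. The hybrid argument in Step~\ref{step:hybrid} follows~\cite{CS,DT}, and the improvement in Step~\ref{step:improve} is a multiplicative form of the boosting argument in~\cite{TTV}. For an $(i,\Sigma)$-array $A$ and a $(j,\Gamma)$-array $B$ with $j<i$, let $A*B$ be the $(j,\Sigma\times\Gamma)$-array with entries $(A_S,B_S)$.

\begin{lemma}\label{lem:one}
Suppose $0\le j<i\le k$, $0<\delta\le1$ and $T$ is an $(i,\Sigma)$-statistic of order $j$. Then there are an alphabet $\Gamma$, a score $R$ and a $(j,\Sigma\times\Gamma)$-statistic $T'$ such that $\log|\Gamma|$ and $\|R\|$ are at most $\poly(\ell,1/\delta,\log|\Sigma|)$, and
\begin{equation}\label{eq:one}
|T(A)-T'(A*B)|\le\delta+\gap_R(A,B)
\end{equation}
for every $(i,\Sigma)$-array $A$ and every $(j,\Gamma)$-array $B$ on any common vertex set $V$.
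\end{lemma}
\begin{proof}
Fix $a_0\in\Sigma$ and let
$$\cE:=\cD_i\setminus\cD_j,\qquad\gamma:=\delta/|\cE|,\qquad L:=\lceil4\gamma^{-2}(\ln|\Sigma|+1)\rceil.$$

\begin{step}
Defining the models and the score.
\end{step}
A \emph{probe} for $e\in\cE$ consists of a sign $\sigma\in\{-1,1\}$ and a map $\beta_S:V^{S\cap e}\to\Sigma$ for each $S\in\cD_i$ with $|S\cap e|\le j$. It defines a function $h:V^e\times\Sigma\to[-1,1]$ by $h(x_e,a):=\sigma T(z)$, where
$$z_S:=\begin{cases}a&\text{if }S=e,\\ \beta_S(x_{S\cap e})&\text{if }|S\cap e|\le j,\\ a_0&\text{otherwise.}\end{cases}$$
The values of $h$ lie in an interval of length $1$. Let
$$\Gamma:=\Big(\{0,\dots,L\}\times\big(\{-1,1\}\times\Sigma^{\cD_i}\big)^L\Big)^{\cE}.$$
A $(j,\Gamma)$-array $B$ encodes, for each $e\in\cE$, a counter $c_e\in\{0,\dots,L\}$ and $L$ probes $h_{e,1},\dots,h_{e,L}$. The counter and the signs are read from $B_\emptyset$, and the map $\beta_S$ of the $b$th probe is the coordinate $(e,b,S)$ of $B_{S\cap e}$. All other coordinates are ignored. Every choice of counters and probes arises from some $B$.

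For $e\in\cE$ and $x_e\in V^e$, define a probability distribution on $\Sigma$ by
$$p_e(a\mid x_e)\ \propto\ \exp\Big(\gamma\sum_{b=1}^{c_e}h_{e,b}(x_e,a)\Big).$$
It is determined by $B[x,e]$, through a rule which does not depend on $V$. So we can define $T'$ to be the expected value of $T$ when the entries indexed by $\cD_j$ are the given elements of $\Sigma$, and those indexed by $e\in\cE$ are drawn independently from the distributions $p_e$. Let
$$R(A,B):=\frac2{\gamma^2}\sum_{e\in\cE}\lambda_e,\qquad\text{where}\quad\lambda_e:=\E_{x_e}\ln p_e(A_e(x_e)\mid x_e)-\frac{\gamma^2c_e}4.$$
This is a score. Since $|\cD_i|\le(\ell+1)^k$ and $-\ln|\Sigma|-\gamma L\le\ln p_e\le0$, both $\log|\Gamma|$ and $\|R\|$ satisfy the required bounds.

If $\gap_R(A,B)\ge1$, then \eqref{eq:one} is trivial. So assume $\gap_R(A,B)<1$. The counter and the probes of $e$ affect only $\lambda_e$, and therefore
\begin{equation}\label{eq:noimprove}
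\text{\em no change to the counter and probes of $e$ increases $\lambda_e$ by $\gamma^2/2$ or more.}
\end{equation}

\begin{step}\label{step:improve}
Showing that no probe tells $A_e$ from its model.
\end{step}
If $c_e=L$, then $\lambda_e\le-\ln|\Sigma|-1$. Resetting $c_e$ to $0$ would give $\lambda_e=-\ln|\Sigma|$, contrary to \eqref{eq:noimprove}. So $c_e<L$. For any probe $h$ for $e$, let
$$\adv(h):=\E_{x_e}\Big[h(x_e,A_e(x_e))-\E_{a\sim p_e(\cdot\mid x_e)}h(x_e,a)\Big].$$
Suppose we replace $h_{e,c_e+1}$ by $h$ and increase $c_e$ by one. By Lemma~\ref{lem:prob}(i), this increases $\lambda_e$ by
$$\E_{x_e}\Big[\gamma h(x_e,A_e(x_e))-\ln\E_{a\sim p_e(\cdot\mid x_e)}e^{\gamma h(x_e,a)}\Big]-\frac{\gamma^2}4\ \ge\ \gamma\adv(h)-\frac{3\gamma^2}8.$$
Thus \eqref{eq:noimprove} gives $\adv(h)\le\gamma$. As $-h$ is also a probe, we have
\begin{equation}\label{eq:adv}
|\adv(h)|\le\gamma\quad\text{for every }e\in\cE\text{ and every probe $h$ for }e.
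\end{equation}

\begin{step}\label{step:hybrid}
Replacing the maps $A_e$ one at a time.
\end{step}
For all $e\in\cE$ and $x_e\in V^e$, draw $\tilde A_e(x_e)$ from $p_e(\cdot\mid x_e)$, independently. Write $\cE=\{e_1,\dots,e_m\}$. Let $A^{(b)}$ be obtained from $A$ by replacing $A_e$ with $\tilde A_e$ for all $e\in\{e_1,\dots,e_b\}$. Then $A^{(0)}=A$ and $\E T(A^{(m)})=T'(A*B)$.

Let $b\in[m]$ and $e:=e_b$. In the expectation $\E[T(A^{(b-1)})-T(A^{(b)})]$, condition on the maps $\tilde A_{e_1},\dots,\tilde A_{e_{b-1}}$ and on $x_{[\ell]\setminus e}$. For $S\ne e$, the entry indexed by $S$ is the same in both terms and is now a function $\beta_S$ of $x_{S\cap e}$ alone. Since $T$ has order $j$, those of these entries with $|S\cap e|>j$ can be replaced by $a_0$ without changing the difference. So the conditional expectation is $\adv(h)$ for some probe $h$ for $e$. Summing \eqref{eq:adv} over $b$ gives $|T(A)-T'(A*B)|\le m\gamma=\delta$.
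\end{proof}

\subsection{Approximating all levels}
We now apply Lemma~\ref{lem:one} repeatedly. Each score receives so much more weight than the later ones that it does not pay to spoil one model in order to simplify the next.

\begin{lemma}\label{lem:all}
Suppose $0\le j<i\le k$, $0<\delta\le1$ and $T$ is an $(i,\Sigma)$-statistic of order $j$. Then there are an alphabet $\Gamma$, a score $R$ and a function $\tau:\Sigma\times\Gamma\to[0,1]$ such that $\log|\Gamma|$ and $\|R\|$ are at most $\poly(\ell,1/\delta,\log|\Sigma|)$, and
$$|T(A)-\tau(A_\emptyset,B_\emptyset)|\le\delta+\gap_R(A,B)$$
for every $(i,\Sigma)$-array $A$ and every $(j,\Gamma)$-array $B$ on any common vertex set.
\end{lemma}
\begin{proof}
We use induction on $j$. The case $j=0$ is Lemma~\ref{lem:one} with $\tau:=T'$. Let $j\ge1$, and apply Lemma~\ref{lem:one} with $\delta/3$ to obtain $\Gamma_1,R_1,T'$. By \eqref{eq:order}, the induction hypothesis applies with $T',j,j-1,\delta/3$ playing the roles of $T,i,j,\delta$. It yields $\Gamma_2,R_2$ and $\tau:\Sigma\times\Gamma_1\times\Gamma_2\to[0,1]$.

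Let $\Gamma:=\Gamma_1\times\Gamma_2$. We view a $(j,\Gamma)$-array $B$ as a $(j,\Gamma_1)$-array $B^1$ together with a $(j-1,\Gamma_2)$-array $B^2$, ignoring the second coordinate on sets of size $j$. Let $M:=1+6\|R_2\|/\delta$ and
$$R(A,B):=2\big(MR_1(A,B^1)+R_2(A*B^1,B^2)\big).$$
This is a score. The bounds on $\log|\Gamma|$ and $\|R\|$ are polynomial, as the induction has at most $k$ steps.

Write $g:=\gap_R(A,B)/2$, $g_1:=\gap_{R_1}(A,B^1)$ and $g_2:=\gap_{R_2}(A*B^1,B^2)$. Changing only $B^2$ shows that $g_2\le g$. Replacing only $B^1$ by a maximizer of $R_1(A,\cdot)$ shows that $Mg_1-2\|R_2\|\le g$, and so $g_1\le g+\delta/3$. Hence
$$|T(A)-\tau(A_\emptyset,B_\emptyset)|\le(\delta/3+g_1)+(\delta/3+g_2)\le\delta+2g,$$
as required.
\end{proof}

\subsection{From scores to weightings}
An array labels ordered tuples, including the empty one, whereas a family of partitions labels nonempty sets. The next lemma removes this difference. Let $\cU$ be the family of all subsets of $[k]$ of size at most $r$. For an alphabet $\Omega$ and $J:\Omega^{\cU}\times\{0,1\}\to[0,1]$, let
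$$\opt_J(H):=\max_\Phi\ \E_{y\in V^k}\,J\big((\Phi(y_U))_{U\in\cU},H(y)\big),$$
where $\Phi$ ranges over all maps $V^0\cup V^1\cup\dots\cup V^r\to\Omega$.

\begin{lemma}\label{lem:sym}
Suppose $J$ is as above, $m\ge k$ is an integer and $t:=m|\Omega|^{k!}$. Then there is an $(r,t)$-weighting $w$ such that every $k$-graph $H$ with at least $m$ vertices satisfies
$$\cut_w(H)=\tfrac12(1+\opt_J(H))\pm k^2/m.$$
\end{lemma}
\begin{proof}
For a $k$-set $e$, let $J_\Phi(e)$ be the average of $J((\Phi(y_U))_U,H(e))$ over all orderings $y$ of $e$. Let $\opt^*:=\max_\Phi\E_eJ_\Phi(e)$. Then $\opt^*=\opt_J(H)\pm\binom k2/m$.

Identify $[t]$ with $[m]\times\Omega^{k!}$, ordered lexicographically. From the label of a vertex $v$ we read its \emph{index} (the coordinate in $[m]$) and two elements $\theta(v),\Phi(v)\in\Omega$. From the label of a $j$-set whose vertices have distinct indices, where $2\le j\le r$, we read the values of $\Phi$ on its $j!$ orderings. Here an ordering is specified by comparing it with the ordering by index.

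Call a $k$-set $e$ \emph{good} if its vertices have distinct indices and a common value of $\theta$. Give a good set the weight $\frac12(1+J_\Phi(e))$, where this common value is used as the value of $\Phi$ on the empty tuple. Give all other sets the weight $0$. Good sets are crossing, and the weight of a crossing set $e$ depends only on its address and on $H(e)$. So this defines a weighting $w$.

For the lower bound, take $\Phi$ attaining $\opt^*$, let every $\theta(v)$ be its value on the empty tuple, and choose the indices at random. Each $k$-set is good with probability at least $1-\binom k2/m$. Thus $\cut_w(H)\ge\frac12(1+\opt^*)-\binom k2/m$.

For the upper bound, consider any family of partitions. Let $V_1,V_2,\dots$ be the level sets of $\theta$, with $V_1$ largest. Let $\Phi$ take the value $\theta(V_1)$ on the empty tuple, and extend it arbitrarily where it is undefined. For $a\ge2$ we have $\binom{|V_a|}k\le|V_1|\binom{|V_a|}{k-1}$. So at most half of the $k$-sets $e\not\subseteq V_1$ are good, and the total weight is at most
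$$\sum_{e\subseteq V_1}\tfrac12(1+J_\Phi(e))+\sum_{e\not\subseteq V_1}\tfrac12\ \le\ \sum_e\tfrac12(1+J_\Phi(e)).$$
Thus $\cut_w(H)\le\frac12(1+\opt^*)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rep}]
Regard $T$ as a $(k,\{0,1\})$-statistic of order $r$, and apply Lemma~\ref{lem:all} with $\delta/2$ to obtain $\Gamma,R,\tau$. Given $H$, define the array $A$ by $A_e(x_e):=H(x_e)$ if $|e|=k$ and $A_S:=0$ if $|S|<k$. Then $T(A)=T(H)$. We claim that
\begin{equation}\label{eq:dc}
\max_B\big(R(A,B)+\tau(0,B_\emptyset)\big)-\max_BR(A,B)=T(H)\pm\delta/2.
\end{equation}
Indeed, the left-hand side equals $\max_B(\tau(0,B_\emptyset)-\gap_R(A,B))$. By Lemma~\ref{lem:all}, every $B$ gives a value of at most $T(H)+\delta/2$, and any $B$ with $\gap_R(A,B)=0$ gives at least $T(H)-\delta/2$.

Let $\Omega:=\Gamma^{\cD_r}$. A map $\Phi:V^0\cup\dots\cup V^r\to\Omega$ determines an $(r,\Gamma)$-array $B$, in which $B_S(x_S)$ is the coordinate $S$ of $\Phi(x_S)$. Every such array arises in this way. In the term of $R$ indexed by $e$, rename $x_e$ as $(y_1,\dots,y_{|e|})$. Then $A[x,e]$ and $B[x,e]$ are determined by $H(y)$ and $(\Phi(y_U))_{U\in\cU}$. Adding up the terms, we obtain
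$$R(A,B)=\E_{y\in V^k}\,J_0\big((\Phi(y_U))_{U\in\cU},H(y)\big)$$
for a function $J_0$ which does not depend on $H$ and satisfies $|J_0|\le\|R\|$. Also, $\tau(0,B_\emptyset)$ is a function $\tau_0$ of $\Phi(y_\emptyset)$. Let
$$D:=\|R\|+1,\qquad J':=\frac12+\frac{J_0}{2D},\qquad J:=J'+\frac{\tau_0-1/2}{2D}.$$
Both $J$ and $J'$ take values in $[0,1]$, and \eqref{eq:dc} becomes
$$T(H)=\tfrac12+2D\big(\opt_J(H)-\opt_{J'}(H)\big)\pm\delta/2.$$
Apply Lemma~\ref{lem:sym} to $J$ and $J'$ with $m:=\lceil16k^2D/\delta\rceil$ to obtain $w$ and $w'$. The theorem follows with $\Lambda:=4D$ and $K:=\max\{m,\log t\}$.
\end{proof}

\section{Sampling a partition problem}

In this section we show that $\cut_w$ can be estimated from little information, and then we deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:noise}.

\subsection{Random sets of vertices}
When only vertices are labelled, sampling theorems of polynomial size go back to~\cite{AVKK,GGR}, and versions with polylogarithmic dependence on the number of labels appear in~\cite{AIM,BCCFM}. For labels on larger sets, Karpinski and Mark\'o~\cite{KM} proved related sampling results with iterated exponential bounds. We need a bound which is polynomial in $\log t$, and we first prove one in a partite setting.

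Let $-1\le j\le k-1$ and $m\ge0$, and let $\cS$ be the family of all subsets of $[m]$ of size at most $j$. (So $\cS$ is empty if $j=-1$.) A \emph{$(j,m,t)$-system} consists of nonempty finite sets $X_1,\dots,X_m$ and a function $F:X_1\times\dots\times X_m\times[t]^{\cS}\to[0,1]$. Its \emph{value} is
$$\omega(F):=\max\ \E_x\,F\big(x,(\phi_S(x_S))_{S\in\cS}\big),$$
where the maximum is over all choices of maps $\phi_S:\prod_{i\in S}X_i\to[t]$. A \emph{$u$-sample} $\xi$ consists of independent random maps $\xi_i:[u]\to X_i$. It defines a system $F^\xi$ on $m$ copies of $[u]$ by $F^\xi(z,\cdot):=F(\xi_1(z_1),\dots,\xi_m(z_m),\cdot)$.

\begin{lemma}\label{lem:partite}
For all $j,m,t,\delta$ there is $u_0=\poly(m+1,\log t,1/\delta)$ such that every $(j,m,t)$-system $F$ satisfies $\E|\omega(F^\xi)-\omega(F)|\le\delta$ whenever $\xi$ is a $u$-sample with $u\ge u_0$.
\end{lemma}

We sample one set at a time. Fixing a vertex lowers $j$ by one, and the induction hypothesis then bounds the number of essentially different labellings of the tuples which avoid $X_1$. This last step adapts the packing argument of Dudley~\cite{Dud}.

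\begin{proof}
We use induction on $j$, and we may assume that $m\ge1$. It suffices to show that replacing $X_1$ alone by $u$ independent random elements $v_1,\dots,v_u$ changes the value by at most $\delta/m$ in expected absolute value. Indeed, the result is again a $(j,m,t)$-system, so we can treat the other sets in turn. If $j=-1$, the new value is an average of $u$ independent variables in $[0,1]$ with mean $\omega(F)$. So the expected change is at most $u^{-1/2}$.

Let $j\ge0$, and let $g$ range over all choices of the maps $\phi_S$ with $1\notin S$. For $v\in X_1$, let $F_{g,v}$ be the $(j-1,m-1,t)$-system on $X_2,\dots,X_m$ obtained by substituting $x_1=v$ and $g$ into $F$. Its free labels are those indexed by sets $S\ni1$, which we rename $S\setminus\{1\}$. Put $f_g(v):=\omega(F_{g,v})$. The labels of tuples through different elements of $X_1$ can be chosen independently. So the values before and after sampling are
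$$\max_g\E_{v\in X_1}f_g(v)\qquad\text{and}\qquad\max_g\frac1u\sum_{i=1}^uf_g(v_i).$$
Let $\eta:=\delta/(10m)$. By Lemma~\ref{lem:prob}(ii), it suffices to prove that for all fixed $v_1,\dots,v_u$ we have
\begin{equation}\label{eq:rad}
\E_\sigma\max_g\Big|\frac1u\sum_i\sigma_if_g(v_i)\Big|\le5\eta.
\end{equation}

By induction there is $u'=\poly(m+1,\log t,1/\delta)$ such that, for a $u'$-sample $\xi$ of $X_2,\dots,X_m$, the function $f_g^\xi(v):=\omega(F_{g,v}^\xi)$ satisfies
\begin{equation}\label{eq:ind}
\E_\xi|f_g^\xi(v)-f_g(v)|\le\eta\quad\text{for all $g$ and $v$.}
\end{equation}
For fixed $\xi$, the function $f_g^\xi$ depends only on the values of $g$ on tuples of sampled elements. So there are at most $N:=t^{(mu')^j}$ possibilities for it.

Let $d(f,f'):=\frac1u\sum_i|f(v_i)-f'(v_i)|$. Let $\cG$ be a maximal set of choices of $g$ such that $d(f_g,f_{g'})>4\eta$ for all distinct $g,g'\in\cG$. By \eqref{eq:ind} and Markov's inequality, each $g$ satisfies $d(f_g,f_g^\xi)\le2\eta$ with probability at least $1/2$. So there is a $\xi$ for which this holds for at least half of all $g\in\cG$. For these $g$, the functions $f_g^\xi$ are distinct by the triangle inequality. Hence $|\cG|\le2N$.

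By maximality, every $f_g$ is within distance $4\eta$ of some $f_{g'}$ with $g'\in\cG$. So by Lemma~\ref{lem:prob}(iii), the left-hand side of \eqref{eq:rad} is at most $4\eta+\sqrt{2\ln(4N)/u}$. This proves \eqref{eq:rad} for all $u\ge2\eta^{-2}\ln(4N)$, which is a polynomial bound.
\end{proof}

\begin{lemma}\label{lem:sample}
For all $t,\delta$ there is $s_0=\poly(\log t,1/\delta)$ such that the following holds. Suppose $w$ is an $(r,t)$-weighting, $H$ is an $n$-vertex $k$-graph and $s_0\le s\le n$. Then a random $s$-set $Q\subseteq V(H)$ satisfies $\E|\cut_w(H[Q])-\cut_w(H)|\le\delta$.
\end{lemma}
\begin{proof}
Let $\eta:=\delta/8$ and $m:=\lceil k^2/\eta\rceil$. Let $u:=\lceil u_0\rceil$, where $u_0$ is given by Lemma~\ref{lem:partite} for $r,m,t,\eta$, and let $s_0:=2k(mu)^2/\eta$. We first show that a random $mu$-set $Q'\subseteq V(H)$ satisfies
\begin{equation}\label{eq:small}
\E|\cut_w(H[Q'])-\cut_w(H)|\le4\eta.
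\end{equation}

Choose disjoint sets $X_1,\dots,X_m\subseteq V(H)$ of size $\lfloor n/m\rfloor$ at random. Define an $(r,m,t)$-system $F$ by averaging, over all $I\in\binom{[m]}k$, the weight which $\{x_i:i\in I\}$ receives when its subsets carry the given labels. Then $\omega(F)$ is the maximum, over all families of partitions, of the average weight of those $k$-sets which meet $k$ of the sets $X_i$. The proportion of the remaining $k$-sets is at most $km/n+\binom k2/m\le\eta$. Thus $\omega(F)=\cut_w(H)\pm\eta$.

A $u$-sample $\xi$ contains a repeated vertex with probability at most $(mu)^2/n\le1/2$. Conditioned on there being no repetition, we therefore have $\E|\omega(F^\xi)-\omega(F)|\le2\eta$. Moreover, the sampled vertices then form a random $mu$-set $Q'$, and $\omega(F^\xi)=\cut_w(H[Q'])\pm\eta$ as before. This proves \eqref{eq:small}.

A random $mu$-subset of $Q$ is a random $mu$-subset of $V(H)$. So the lemma follows by applying \eqref{eq:small} to both $H$ and $H[Q]$.
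\end{proof}

\subsection{Sparse and noisy views}
Extend each $w(\alpha,\cdot)$ to an affine function on $\mathbb R$, whose slope then lies in $[-1,1]$. This defines $\cut_w(Z)$ for every real function $Z$ on $k$-sets. Given a $(p,\rho)$-view of $G$, let $Y_e$ be $1$ or $-1$ if $e$ is reported as an edge or a non-edge, respectively, and let $Y_e:=0$ if $e$ is not revealed. Put
\begin{equation}\label{eq:Z}
Z(e):=\frac12+\frac{Y_e}{2p\rho}.
\end{equation}

\begin{lemma}\label{lem:view}
There is a constant $C_0=C_0(k)\ge1$ such that the following holds. Suppose $w$ is an $(r,t)$-weighting, $G$ is a $k$-graph on $s\ge k$ vertices and $p\rho^2s^{k-r}\ge C_0\delta^{-2}\log t$. Then $\cut_w(Z)=\cut_w(G)\pm\delta$ with probability at least $0.99$.
\end{lemma}
\begin{proof}
The variables $Z(e)-G(e)$ are independent. They have mean $0$, absolute value at most $1/(p\rho)$ and variance at most $1/(4p\rho^2)$. By Bernstein's inequality, for a fixed family of partitions the average weights with respect to $Z$ and $G$ differ by more than $\delta$ with probability at most $2\exp(-\delta^2p\rho^2\binom sk/2)$. There are at most $t^{rs^r}$ families of partitions and $\binom sk\ge(s/k)^k$. So a union bound completes the proof.
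\end{proof}

\subsection{The proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:noise}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), take the test $T$ from Lemma~\ref{lem:canon} and apply Theorem~\ref{thm:rep} with $\delta=0.05$. We obtain $K=\poly(q)$ and $\Lambda,w,w'$, and $n\ge K$ if $C$ is large. Then $\Lambda(\cut_w-\cut_{w'})$ is at least $0.1$ on $\cY$ and at most $-0.1$ on $\cN$. So the promise problem is $(r,10K)$-separated.

For (ii), let $w,w'$ be the separating weightings. Let $\delta:=1/(10K)$ and $L:=C_0\delta^{-2}K$. Choose an integer $s=\poly(K)$ which is at least $100\cdot2^kL/\delta$ and at least the value $s_0$ which Lemma~\ref{lem:sample} gives for $\delta/100$. If $C$ is large, then $s^k\le K^C\le n$. Let $p:=Ls^{r-k}\le1$.

The tester picks a random $s$-set $Q$ and selects each $k$-subset of $Q$ independently with probability $p$. It discards every selected set which shares more than $r$ vertices with another selected set, and it queries the rest. So it is non-adaptive, has order $r$ and makes at most $s^k$ queries. Let $Z$ be given by \eqref{eq:Z} for the $(p,1)$-view of $H[Q]$ formed by all selected sets. Let $Z'$ be obtained from $Z$ by setting $Y_e:=0$ for the discarded sets. The tester knows $Z'$, and it accepts if $\cut_w(Z')\ge\cut_{w'}(Z')$.

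A selected set is discarded with probability at most $2^ks^{k-r-1}p=2^kL/s\le\delta/100$. So the average of $|Z(e)-Z'(e)|$ over all $e\in\binom Qk$ has expectation at most $\delta/100$. This average bounds $|\cut_w(Z)-\cut_w(Z')|$, and likewise for $w'$. By Markov's inequality and Lemmas~\ref{lem:sample} and~\ref{lem:view}, with probability at least $0.95$ we have
$$\cut_w(Z')=\cut_w(H)\pm3\delta\quad\text{and}\quad\cut_{w'}(Z')=\cut_{w'}(H)\pm3\delta.$$
Since $6\delta<1/K$, the tester is then correct.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:noise}]
Let $\ell:=kq$. We have $n\ge s\ge q^{C/k}$. So if $C$ is large, then $s\ge10^6\ell^2$, we can take $T,K,\Lambda,w,w'$ as in the proof of Theorem~\ref{thm:main}(i), and $s\ge K$.

Let $T^*(H)$ be defined like $T(H)$, but using only tuples with distinct entries. On $k$-graphs with at least $s$ vertices, $T^*$ and $T$ differ by at most $\ell^2/s$. We have $\E T^*(H[Q])=T^*(H)$. Two independent tuples with distinct entries, taken either both from $Q$ or both from $[n]$, are disjoint with probability at least $1-\ell^2/s$. Conditioned on being disjoint, they have the same joint distribution in both cases. So the variance of $T^*(H[Q])$ is at most $2\ell^2/s$. By Chebyshev's inequality, $T(H[Q])=T(H)\pm0.05$ with probability at least $0.99$.

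In this event, $\Lambda(\cut_w(H[Q])-\cut_{w'}(H[Q]))$ is at least $0.05$ if $H\in\cY$ and at most $-0.05$ if $H\in\cN$. If $C$ is large, Lemma~\ref{lem:view} applies to $w$ and $w'$ with $H[Q],1/(50K)$ playing the roles of $G,\delta$. So with probability at least $0.97$, the sign of $\cut_w(Z)-\cut_{w'}(Z)$ gives the correct answer.
\end{proof}

\end{document}
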